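\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ph}{\varphi}
\newcommand{\Wex}{W^{\mathrm{expl}}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

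\title[Serre weights for ramified fields without genericity]{Serre weights for ramified fields without genericity:\\ \textit{Cuts and cyclic vectors}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33, 11F80}

\begin{document}

\begin{abstract}
We prove an explicit form of the weight part of Serre's conjecture for definite unitary groups of any rank $n$, with no genericity hypothesis on the Galois representation. The representation is assumed semisimple above a prime $p>10n^7$, and the ramification indices at $p$ lie between $20n^5$ and $p$. The result applies to every Serre weight at distance at least $5n^5$ from the Steinberg walls, including weights on the other walls of the alcoves. The main input is a determination of the semisimple points on the corresponding components of the Emerton--Gee stack.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

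Let $p$ be a prime. A mod $p$ Galois representation $\rbar$ which arises from one automorphic form arises from many, and the weight part of Serre's conjecture asks which weights occur among them. For forms of $\GL_n$ the answer should be a set of \emph{Serre weights}, that is, irreducible mod $p$ representations of $\GL_n(k)$, attached to each local representation $\rhobar:G_K\to\GL_n(\overline{\F}_p)$ above $p$. For semisimple $\rhobar$, Gee, Herzig and Savitt \cite[\S5.1]{GHS} predict, for every $p$-adic field $K$, that a weight occurs exactly when $\rhobar$ has a crystalline lift of that weight. Explicit recipes were given in \cite{BDJ,Sch} for $n=2$, and by Herzig \cite{Her09} and Bhatt--Gee--Kisin \cite{BGK} for unramified $K$.

For $n=2$ the conjecture is a theorem \cite{GLS14,GLS15}. For $n=3$, $K=\Q_p$ and generic $\rhobar$ it was proved by Le, Le Hung, Levin and Morra \cite{LLLM18}, who later treated all $n$ for unramified $K$ and sufficiently generic $\rhobar$ \cite{LLLM23}. Over ramified fields they obtained the extremal weights of a generic $\rhobar$ \cite{LLLM22}. Much less is known without genericity. Weight elimination for unramified $K$ is proved in \cite{BGK}, and Bartlett, Le Hung and Levin \cite{BLL} describe the weights for $n=3$ in terms of Breuil--M\'ezard cycles.

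Genericity is used twice in the local theory of \cite{LLLM18}: it makes the Kisin variety a point, and it allows one to solve the monodromy condition by dividing by differences of inertial weights. Both uses are lost when these differences are small. In this paper we show that ramification can be spent to move the differences apart, and that the amount needed depends only on $n$. This determines Serre weights in every dimension for arbitrarily degenerate semisimple $\rhobar$.

\medskip\noindent\textbf{\emph{Results on local Galois representations.}}
Let $K/\Q_p$ have residue field $k$ and ramification index $e$, and let $n\ge2$. Our hypothesis is
\begin{equation}\label{star}
20n^5\le e<p,\qquad p>10n^7 .
\end{equation}
We call a Serre weight $F(\lambda)$ \emph{moderate} if $\lambda_{j,i}-\lambda_{j,i+1}\le p-5n^5$ for all $i$ and all embeddings $j$ of $k$. Nothing is required of the non-simple roots, so a moderate weight may lie on any number of alcove walls. Let $\eta=(n-1,\dots,1,0)$. In Definition \ref{def:expl} we attach to $\rhobar$ an explicit set $\Wex(\rhobar)$. It consists of the $F(\lambda)$ for which $\rhobar$ has inertial exponents $\nu+\zeta$, where $\nu\uparrow\lambda+\eta$ as in \cite{BGK} and $\zeta$ is in the convex hull of the permutations of $(e-1)\eta$.

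\begin{thm}\label{thm:local}
Assume \eqref{star}. Let $\rhobar:G_K\to\GL_n(\overline{\F}_p)$ be any semisimple representation and $\sigma$ a moderate Serre weight. The following are equivalent.
\begin{enumerate}
\item $\sigma\in\Wex(\rhobar)$.
\item $\rhobar$ has a crystalline lift of some Hodge type lifting $\sigma$.
\item $\rhobar$ has a crystalline lift of every Hodge type lifting $\sigma$.
\item $\rhobar$ lies on the component $\cX_\sigma$ of the Emerton--Gee stack.
\end{enumerate}
The implication $(2)\Rightarrow(1)$ holds for every $\sigma$, as soon as $e\ge n$ and $p>n+1$.
\end{thm}

The main implication is $(1)\Rightarrow(4)$, which exhibits $\rhobar$ as a limit of ordinary representations of weight $\sigma$. Its proof has three steps.
\begin{enumerate}
\item We describe ordinary representations by lattices with a logarithmic connection. Such a lattice is ordinary as soon as its Hodge flag comes from a cyclic vector for the residue of the connection (Proposition \ref{prop:cyclic}).
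\item On a divisor where the flag ceases to be cyclic, a neighbouring lattice is cyclic of smaller type (Proposition \ref{prop:cut}). We call this operation a \emph{cut}. At most $4n^5$ cuts at each embedding make the residue regular semisimple, and they can be chosen to preserve condition (1) exactly (\S\ref{sec:comb}).
\item Once the residue is regular semisimple, we write down a family of cyclic lattices degenerating to $\rhobar$. Its existence is an interpolation problem for power series (Lemma \ref{lem:horace}).
\end{enumerate}
Step (2) takes the place of the genericity hypothesis.

\medskip\noindent\textbf{\emph{Global applications.}}
Let $F/F^+$ be a CM extension and $G$ a definite unitary group of rank $n$, as in \S\ref{sec:setup}. Write $W(\rbar)$ for the set of modular Serre weights of $\rbar:G_F\to\GL_n(\overline{\F}_p)$, and $\rhobar_v$ for its local components above $p$.

\begin{thm}\label{thm:global}
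Suppose that $F^+_v$ satisfies \eqref{star} and that $\rhobar_v$ is semisimple for every $v\mid p$. Suppose that $\rbar$ satisfies the Taylor--Wiles conditions of \S\ref{sec:setup} and is potentially diagonalizably automorphic. Then for moderate Serre weights $\sigma_v$,
\[
\textstyle\bigotimes_{v\mid p}\sigma_v\in W(\rbar)\iff \sigma_v\in\Wex(\rhobar_v)\ \text{ for all }v\mid p .
\]
The implication from left to right holds for all Serre weights.
\end{thm}

To pass from Theorem \ref{thm:local} to Theorem \ref{thm:global}, we show that a semisimple point of $\cX_\sigma$ has potentially diagonalizable lifts whose slopes are arbitrarily close to the ordinary ones (Theorem \ref{thm:PD}). Such a lift detects $\sigma$ itself, and not merely some constituent of a type containing $\sigma$. This is how we reach the shadow weights.

These results fall short of the full conjecture in two ways. They say nothing about existence of weights when \eqref{star} fails, and in particular when $K$ is unramified. For weights which are not moderate, a proportion of at most $5n^6/p$ at each embedding, we prove only elimination. We have not tried to optimize the constants.

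\medskip\noindent\textbf{\emph{Overview of the paper.}}
In \S\ref{sec:elim} we define $\Wex$ and prove elimination. The use of the $\Z/p$-grading on a Frobenius pullback is taken from \cite{BGK}, and the passage to monomial lattices follows \cite{CN,BGK}. Section \ref{sec:log} introduces lattices with a connection, and cuts. For Hodge--Tate weights in $[0,p-1]$, a truncated monodromy operator is used in a similar way in \cite{BLL}. Section \ref{sec:comb} is combinatorial, and \S\ref{sec:tame} proves Theorem \ref{thm:local}. In \S\ref{sec:PD} we prove potential diagonalizability by connecting points of Kisin varieties after base change, a strategy going back to \cite{Kis09,Gee} and also used in \cite{BLL}. Theorem \ref{thm:global} is proved in \S\ref{sec:appl}.

\subsection{Notation}
Put $\F=\overline{\F}_p$. We write $\cO$ for the ring of integers in a finite extension of $\Q_p$, enlarged whenever necessary, and $\varpi$ for a uniformizer. Let $f=[k:\F_p]$, $K_0=W(k)[1/p]$, and let $\pi$ be a uniformizer of $K$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. The embeddings $k\to\F$ are indexed by $j\in\Z/f$, with fundamental characters $\omega_j$. For $\gamma=(\gamma_{j,i})\in(\Z^n)^f$ put $\omega^{\gamma_i}=\prod_j\omega_j^{\gamma_{j,i}}$, extended to $G_K$ using $\pi$. A Hodge type \emph{lifts} $F(\lambda)$ if, among the $e$ embeddings of $K$ above $j$, one has weights $\lambda_j+\eta$ and the others have weights $\eta$.

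We use \'etale $\ph$-modules $D=\bigoplus_jD^{(j)}$ over $(k\otimes\F)(\!(u)\!)$ for $K_\infty=K(\pi^{1/p^\infty})$, indexed so that $\ph(D^{(j-1)})\subset D^{(j)}$. Galois representations are attached to $\ph$-modules, and to points of the Emerton--Gee stack $\cX$ of \cite{EG}, by the contravariant functor. For a lattice $M\subset D$, we write $\ph^*M$ for the lattice spanned by $\ph(M)$. Put $\theta=u\,d/du$. If $L$ has a basis $(x_i)$ and $L'$ has the basis $(u^{-\gamma_i}x_i)$, we put $\inv(L,L')=\gamma$, up to permutation.

Let $[r]=\{1,\dots,r\}$, let $\one_I\in\Z^n$ be the indicator vector of $I\subset[n]$, and let $\alpha_{il}=\one_{\{i\}}-\one_{\{l\}}$. We write $P(y)$ for the convex hull of the permutations of $y$, and $x\prec y$ if $x\in P(y)$. If $y$ and $y'$ are decreasing, then $P(y+y')=P(y)+P(y')$.

\section{Kisin modules modulo $p$ and weight elimination}\label{sec:elim}

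\subsection{The explicit weights}
For $\nu,\mu\in\Z^n$, write $\nu\uparrow\mu$ if
\[
\lfloor(\nu+a)/p\rfloor\prec\lfloor(\mu+a)/p\rfloor\quad\text{for all }a\in\Z,
\]
the operations being taken entrywise. Put $N_\nu(b)=\#\{(i,t):t\ge0,\ \nu_i-pt>b\}$. By the usual test for majorization, $\nu\uparrow\mu$ if and only if $N_\nu(b)\le N_\mu(b)$ for all $b\in\Z$, with equality for $b\ll0$. In particular $\nu$ and $\mu$ then have the same residues modulo $p$, with multiplicity.

Every \'etale $\ph$-module is graded: $D=\bigoplus_{a=0}^{p-1}u^a\ph(D)$. A lattice is \emph{graded} if it has the form $L=\bigoplus_au^a\ph(L_a)$. The $L_a$ form a periodic chain of lattices, so graded lattices are the points of partial affine flag varieties. The Bruhat order on such a variety is detected by its projections to affine Grassmannians \cite[Theorem 2.6.1]{BB}. Hence
\begin{equation}\label{eq:closure}
\nu\uparrow\mu\iff u^{-\nu}\F[\![u]\!]^n\in\overline{\GL_n(\F[\![u^p]\!])\,u^{-\mu}\F[\![u]\!]^n}.
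\end{equation}
So $\uparrow$ is the relation of \cite{BGK}, applied to decreasing rearrangements.

A \emph{monomial basis of exponent $\gamma\in(\Z^n)^f$} for $D$ consists of bases $(b^{(j)}_i)_i$ of the $D^{(j)}$ with
\[
\ph(b_i^{(j-1)})=t_{j,i}\,u^{\gamma_{j,i}}\,b^{(j)}_{w_j(i)},\qquad t_{j,i}\in\F^\times,\ w_j\in S_n .
\]
For $\kappa\in\Z^n$, replacing $b^{(j)}_{w_j(i)}$ by $u^{-\kappa_i}b^{(j)}_{w_j(i)}$ has the following effect:
\begin{equation}\label{eq:rescale}
\text{$\kappa$ is added to $\gamma_j$, and $p\,w_j(\kappa)$ is subtracted from $\gamma_{j+1}$.}
\end{equation}

\begin{defn}\label{def:expl}
Let $\rhobar$ be semisimple. Then $F(\lambda)\in\Wex(\rhobar)$ if the \'etale $\ph$-module of $\rhobar$ has a monomial basis of exponent $\nu+\zeta$, where $\nu_j,\zeta_j\in\Z^n$ satisfy $\nu_j\uparrow\lambda_j+\eta$ and $\zeta_j\prec(e-1)\eta$ for all $j$.
\end{defn}

\subsection{Elimination}

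\begin{prop}\label{prop:elim}
Suppose $e\ge n$ and $p>n+1$. If a semisimple $\rhobar$ has a crystalline lift of a Hodge type lifting $F(\lambda)$, then $F(\lambda)\in\Wex(\rhobar)$.
\end{prop}

\begin{proof}
Put $\mu=\lambda+\eta$. After a twist, $0\le\mu_{j,i}\le h:=(n-1)p$. Let $\fM$ be the Kisin module of the lift. Fix $j$, regard $\pi$ as an element of $\cO$ through the embedding carrying $\mu_j$, and set $z=u-\pi$. Let $\fM^*\subset\fM^{(j)}$ be the span of $\ph(\fM^{(j-1)})$, and let
\[
\Lambda=\fM^{(j)}\cap z^{-h}\fM^* .
\]
The modules $\Lambda/\fM^*$ and $\fM^{(j)}/\Lambda$ are $\cO$-free, and the second accounts for the other $e-1$ embeddings above $j$. By semicontinuity of elementary divisors,
\begin{equation}\label{eq:el1}
\inv(\overline\Lambda,\overline{\fM}{}^{(j)})\prec(e-1)\eta .
\end{equation}
We claim that $\overline\Lambda$ is graded and that
\begin{equation}\label{eq:el2}
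\inv(\overline{\fM}{}^{(j-1)},\overline\Lambda_a)\prec\lfloor(\mu_j+a)/p\rfloor\qquad(0\le a<p).
\end{equation}

Let $\mathcal N$ be the monodromy operator of the Breuil module, a derivation over $-\theta$. Let $B$ be its matrix in the image under $\ph$ of a basis of $\fM^{(j-1)}$. By \cite[Proposition 4.7]{GLS14}, the entries of $B$ lie in Breuil's ring $S$ and are series in $u^p$ without constant term. Thus
\[
B=\sum_{i\ge1}B_i\,u^{pi}/\lfloor pi/e\rfloor!,\qquad B_i\in\mathrm{Mat}_n(\cO).
\]
For $i<e$ the factorial is a unit. For $i\ge e$, the coefficients of $u^{pi-1}/\lfloor pi/e\rfloor!$ modulo $z^h$ have $\pi$-adic valuation at least $pi-h-pi/(p-1)>0$. Hence $\mathfrak d=-zu^{-1}\mathcal N$ preserves $\mathcal P=\fM^*/z^h\fM^*$. Modulo $\varpi$ it preserves each graded piece $u^a\ph(\overline{\fM}{}^{(j-1)}/u^{n-1})$, and acts there as $a$ plus a nilpotent operator.

By \cite[\S1.2]{Kis06}, the $z$-adic completion of $\fM^*[1/p]$ has a basis $(x_i)$ killed by $\mathcal N$ such that $(z^{-\mu_{j,i}}x_i)$ is a basis for the completion of $\Lambda[1/p]$. So $\mathfrak d$ has integer eigenvalues, and it preserves the saturated submodule $\mathcal Q=z^h\Lambda/z^h\fM^*$ of $\mathcal P$. Decompose $\mathcal P$ and $\mathcal Q$ according to the residue $a$ of the eigenvalue modulo $p$. Reduction modulo $\varpi$ shows that $\overline\Lambda$ is graded. The operator $z^p$ acts on the free $\cO$-module $\mathcal P_a/\mathcal Q_a$. Its Jordan type is $n-1-\lfloor(\mu_j+a)/p\rfloor$ in characteristic zero, and $n-1-\inv(\overline{\fM}{}^{(j-1)},\overline\Lambda_a)$ modulo $\varpi$. This proves \eqref{eq:el2}.

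Now choose a monomial basis $(b_i^{(j)})$ of $D=\overline\fM[1/u]$ adapted to a decomposition into irreducible summands. There is a unique way to give the monomials $u^mb_i^{(j)}$ rational degrees so that $u$ has degree $1$ and $\ph$ multiplies degrees by $p$. For fixed $j$, the monomials in one summand have distinct degrees, because the inertial characters of an irreducible representation are distinct. Order the monomials by degree, breaking ties by a fixed ordering of the summands. For a lattice $L$, let $\gr L$ be the lattice spanned by the lowest monomials of its elements. This is the limit of $L$ under a cocharacter, independent of $L$, of the diagonal torus extended by loop rotation. Hence $\inv(\gr L,\gr L')\prec\inv(L,L')$. The order is compatible with $u$ and $\ph$, so $(\gr L)_a=\gr(L_a)$ for graded $L$. Thus \eqref{eq:el1} and \eqref{eq:el2} hold for $\gr\overline\fM$ and $\gr\overline\Lambda$.

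Rescale the $b^{(j)}_i$ so that they span $\gr\overline\fM$. Then $\gr\overline\Lambda$ has a basis $u^{-\nu_{j,i}}\ph(b_i^{(j-1)})$ with $\nu_j\uparrow\mu_j$, and $\gr\overline{\fM}{}^{(j)}$ has a basis $u^{-\nu_{j,i}-\zeta_{j,i}}\ph(b_i^{(j-1)})$ with $\zeta_j\prec(e-1)\eta$.
\end{proof}

\begin{rmk}
The last two paragraphs also show that the basis in Definition \ref{def:expl} can be taken adapted to the irreducible summands. Hence $\Wex(\rhobar)$ depends only on $\rhobar|_{I_K}$.
\end{rmk}

\section{Lattices with a connection}\label{sec:log}

From now on $K$ is tamely ramified, and we choose $\pi$ so that $[c]\pi^e=-p$ for some $c\in k^\times$. In \S\ref{sec:galois} we assume only $p\ge2n$; after that we assume \eqref{star}.

\subsection{The Galois action}\label{sec:galois}

\begin{defn}
Let $R$ be a finite type $\F$-algebra. A \emph{log lattice} over $R$ consists of a projective graded lattice $M$ in an \'etale $\ph$-module of rank $n$ over $(k\otimes R)(\!(u)\!)$, and a derivation $\nabla$ of $M$ over $\theta$, given modulo $u^{ne}$, with the following properties.
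\begin{enumerate}
\item For each $j$ there is $b$ with $u^{b+(n-1)pe}M^{(j)}\subset(\ph^*M)^{(j)}\subset u^bM^{(j)}$.
\item Whenever $u^a\ph(y)\in M$, we have
\begin{equation}\label{eq:log}
\nabla(u^a\ph(y))\equiv u^a\ph(ay+cu^e\nabla y)\pmod{u^{ne}M}.
\end{equation}
\end{enumerate}
\end{defn}

The right side of \eqref{eq:log} defines a derivation modulo $u^{pe}$, so it suffices to check \eqref{eq:log} on a homogeneous basis. By (1), this derivation depends only on $\nabla$ modulo $u^{ne}$. So $\nabla$ has a unique refinement modulo $u^{pe}$ satisfying \eqref{eq:log} modulo $u^{pe}M$, and we always use this refinement.

Let $\mathbf C^\flat$ be the tilt of the completed algebraic closure $\mathbf C$ of $K$. Let $\widetilde M$ be the completed base change of $M$ along $k[\![u]\!]\to\cO_{\mathbf C^\flat}$, $u\mapsto(\pi,\pi^{1/p},\dots)$.

\begin{prop}\label{prop:galois}
For a log lattice $M$ over $R$, there is a functorial continuous semilinear action of $G_K$ on $\widetilde M$ which commutes with $\ph$, and for which $G_{K_\infty}$ fixes $M$. Thus $M$ defines a point of $\cX(R)$. A graded $\nabla$-stable lattice between $uM$ and $M$, or between $M$ and $u^{-1}M$, which satisfies \textup{(1)} is a log lattice defining the same point.
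\end{prop}

\begin{proof}
Write $\exp(X)=\sum_{i<p}X^i/i!$, and let $\underline\epsilon=(1,\zeta_p,\dots)\in\cO_{\mathbf C^\flat}$. The map $x\mapsto(x^{1/p})^\sharp$ identifies $\cO_{\mathbf C^\flat}/u^{pe}$ with $\cO_{\mathbf C}/p$, sending $u^p$ to $\pi$ and $\underline\epsilon$ to $\zeta_p$. By Dwork's congruence, $\zeta_p\equiv\exp(\pi')$ modulo $p$ for a $(p-1)$st root $\pi'$ of $-p$. So there is $\vartheta\in\cO_{\mathbf C^\flat}$ with
\[
\vartheta^{p-1}=\ph(cu^e),\qquad\underline\epsilon\equiv\exp(\vartheta)\pmod{u^{pe}}.
\]
For $g\in G_K$ write $g(u)=\underline\epsilon^{a(g)}u$ and $\vartheta_g=a(g)\vartheta$. Modulo $u^{pe}$, the element $g$ acts on $k[\![u]\!]$ by $\exp(\vartheta_g\theta)$, and $g\mapsto\vartheta_g$ is a cocycle. Hence $T_g=\exp(\vartheta_g\nabla)$ defines a semilinear action on $\widetilde M/u^{pe}$.

For a $g$-semilinear endomorphism $T$ of $\widetilde M[1/u]$, put $\Phi(T)=\ph T\ph^{-1}$. By (1), if $T\equiv T'$ modulo $u^m$, then $\Phi(T)\equiv\Phi(T')$ modulo $u^{pm-(n-1)pe}$. This exponent exceeds $m$ for $m\ge ne$. We check that $\Phi(T_g)\equiv T_g$ modulo $u^{pe}$. Let $x=u^a\ph(y)\in M$. The operator $\Xi=cu^e\nabla$ preserves $M_a$, and $c^iu^{ei}\nabla^i\equiv\Xi^i$ modulo $u^e$ on $M_a$. Modulo $u^{pe}\widetilde M$ we therefore have
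\[
\Phi(T_g)x\equiv\exp(a\vartheta_g)\sum_{i<p}\frac{\vartheta_g^{pi}}{i!}u^a\ph(\nabla^iy)
\equiv\sum_{i<p}\frac{\vartheta_g^{i}}{i!}u^a\ph\big((a+\Xi)^iy\big)\equiv\exp(\vartheta_g\nabla)x .
\]
Iterating $\Phi$ gives a unique $\ph$-equivariant operator congruent to $T_g$ modulo $u^{ne}$. The convergence is uniform in $g$, which gives continuity. Uniqueness gives the group law, functoriality, and the triviality of $G_{K_\infty}$ on $M$. It also gives the last assertion, since that change of lattice loses at most one power of $u$ and $pe-1\ge ne$. Finally, \'etale $(\ph,G_K)$-modules with coefficients in $R$ are points of $\cX(R)$ by \cite[Proposition 2.7.8]{EG}.
\end{proof}

We also need a criterion for ordinarity. Let $\gamma\in(\Z^n)^f$ with each $\gamma_j$ strictly decreasing. Let $M$ be any lattice over $\F$ with $\inv((\ph^*M)^{(j)},M^{(j)})\prec\gamma_j$. Then $\ph:\wedge^rM^{(j-1)}\to\wedge^rD^{(j)}$, divided by $u^{\gamma_{j,n-r+1}+\dots+\gamma_{j,n}}$, gives an endomorphism $\ph_r$ of $\wedge^rM$. Let $T_r$ be the trace of $\ph_r^f$ on $\wedge^rM^{(0)}/u$. We call $M$ \emph{ordinary of exponent $\gamma$} if all $T_r\ne0$. Its \emph{parameters} are then the ratios $T_r/T_{r-1}$.

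\begin{lemma}\label{lem:ord}
An ordinary lattice has a basis in which the matrices of $\ph$ are $u^{\gamma_j}B_j$, with $B_j\in\GL_n(\F[\![u]\!])$ lower triangular. The lattice is determined by $\gamma$ and the resulting flag in $D$. Any $\ph$-equivariant action of $G_K$ on $\widetilde M$ preserves this flag. The associated representation is upper triangular, with diagonal characters $\omega^{\gamma_1},\dots,\omega^{\gamma_n}$ twisted by the unramified characters given by the parameters.
\end{lemma}

\begin{proof}
Modulo $u$, the map $\ph_1$ has rank at most one and is not nilpotent. So $\bigcap_m\ph_1^m(M)$, where images are replaced by their spans, is a direct summand of rank one. The quotient by it is again ordinary, and induction gives the basis. The same description of the flag applies to $\widetilde M$, so it is Galois stable. If two ordinary lattices with the same flag differ by lower triangular matrices $X_j$, then $B_j\ph(X_{j-1})=(u^{-\gamma_j}X_ju^{\gamma_j})B_j'$. This conjugation does not increase pole orders, whereas $\ph$ multiplies them by $p$. So the $X_j$ are integral, and by symmetry so are their inverses.
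\end{proof}

\subsection{Cyclic lattices}
The \emph{gaps} of $\mu\in(\Z^n)^f$ are the integers $\mu_{j,i}-\mu_{j,i+1}$. In this subsection all gaps lie in $(p(e+1)/2,\,pe]$. A log lattice has \emph{type $\mu$} if, locally on the base, each $M^{(j-1)}$ has a basis $(y_i)$ such that the elements
\[
x_i=u^{-\mu_{j,i}}\ph(y_i)
\]
form a basis of $M^{(j)}$. Let $\cT(\mu)$ be the stack of log lattices of type $\mu$. Let $\Theta_j$ and $C_j$ be the matrices of $\nabla$ in the bases $y$ and $x$. Dropping $j$, condition \eqref{eq:log} reads
\begin{equation}\label{eq:matrix}
C_{il}\equiv-\mu_i\delta_{il}+\ph(c)\,u^{pe+\mu_i-\mu_l}\,\ph(\Theta_{il})\pmod{u^{ne}}.
\end{equation}
It follows that $C(0)$ is lower triangular, and that $C(0)_{il}=0$ unless $\mu_i\equiv\mu_l$ modulo $p$. It also follows that $\Theta_{il}\equiv0$ modulo $u^2$ for $i\ge l+2$. Put $\psi_{j,r}=(\Theta_j)_{r+1,r}$.

The basis $y$ is unique up to the group
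\[
\mathcal G_j=\{Y\in L^+\GL_n:\ u^{\mu_j}\ph(Y)u^{-\mu_j}\in L^+\GL_n\},
\]
whose elements are upper triangular modulo $u^2$. So $\psi_{j,r}$ is well defined modulo $u^2$, up to a unit. A point of $\cT(\mu)$ is \emph{cyclic} if every $\psi_{j,r}$ is a unit; this is the condition defining an oper, imposed modulo $u$. At a cyclic point, $\Theta_j(0)$ is a Hessenberg matrix with nonzero subdiagonal. Hence:
\begin{equation}\label{eq:transv}
\parbox{0.84\textwidth}{$\Theta_j(0)$ has only finitely many invariant subspaces, and each one of dimension $n-r$ is complementary to $\langle y_1,\dots,y_r\rangle$.}
\end{equation}
Let $\cX(\mu)\subset\cX$ be the closure of the image of the cyclic points, and put
\[
\delta(\mu)=\sum_j\sum_{l<i}\min\big(e,\lceil(\mu_{j,l}-\mu_{j,i})/p\rceil\big).
\]

\begin{prop}\label{prop:cyclic}
\begin{enumerate}
\item $\cT(\mu)$ is an algebraic stack of finite type, and its irreducible components have dimension at least $\delta(\mu)$.
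\item The cyclic locus is smooth of dimension $\delta(\mu)$.
\item Cyclic points are ordinary of exponent $\mu$. If all gaps are less than $pe$, the parameters define a smooth map from the cyclic locus to $\mathbb G_m^n$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The two bases of $M^{(j-1)}$ are related by $x=yQ_j$ with $Q_j\in L^+\GL_n$. If we forget $\nabla$, we obtain the quotient of $\prod_jL^+\GL_n$ by $\prod_j\mathcal G_j$, acting by
\[
Q_j\mapsto Y_j^{-1}Q_j\,u^{\mu_{j-1}}\ph(Y_{j-1})u^{-\mu_{j-1}} .
\]
As in \cite[\S2]{PR}, successive approximation shows that a sufficiently deep congruence subgroup acts freely, with its cosets as orbits. So the quotient is smooth of dimension $\sum_j\sum_{l<i}\lceil(\mu_{j,l}-\mu_{j,i})/p\rceil$. Adjoin the coefficients of the $C_j$ modulo $u^{ne}$ as variables, and set
\[
\Theta_j=Q_jC_{j-1}Q_j^{-1}-\theta(Q_j)Q_j^{-1}.
\]
The terms of nonnegative degree in \eqref{eq:matrix} give one equation for each new variable. The polar terms give $\max(0,\lceil(\mu_{j,l}-\mu_{j,i})/p\rceil-e)$ equations for each $j$ and $l<i$. This proves (1).

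(2) Let $\mathfrak b\subset\mathfrak g=\mathfrak{gl}_n$ be the upper triangular matrices. The equations \eqref{eq:matrix} are independent linear equations in the $C_j$ and the $\Theta_j\bmod\mathfrak b[\![u]\!]$. A first order variation $\dot Q_j=X_jQ_j$, $\dot C_j$ gives
\[
\dot\Theta_j=Q_j\dot C_{j-1}Q_j^{-1}-(\theta+\ad\Theta_j)X_j .
\]
At a cyclic point, $m+\ad\Theta_j(0):\mathfrak g\to\mathfrak g/\mathfrak b$ is surjective for every scalar $m$. Indeed, for $h\ge0$ the subdiagonal part of $\Theta_j(0)$ maps the $h$th subdiagonal onto the $(h+1)$st, and the other terms do not move entries downwards. Working one power of $u$ at a time, we see that
\begin{equation}\label{eq:surj}
\theta+\ad\Theta_j:\ u^m\mathfrak g[\![u]\!]\to u^m(\mathfrak g/\mathfrak b)[\![u]\!]\quad\text{is surjective for all }m\ge0 .
\end{equation}
So the $\dot C_j$ and the $\dot\Theta_j\bmod\mathfrak b[\![u]\!]$ can be prescribed freely, and the Jacobian has full rank.

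(3) Modulo $u$, the map $\ph_r$ sends $y_{n-r+1}\wedge\dots\wedge y_n$ to $x_{n-r+1}\wedge\dots\wedge x_n$ and kills the other basis vectors. So $T_r$ is the product of the lower right $r\times r$ minors of the $Q_j(0)$. The subspace $\langle x_{n-r+1},\dots,x_n\rangle$ is $C(0)$-invariant, so these minors are nonzero by \eqref{eq:transv}.

Now fix $j$ and a constant diagonal matrix $X$. Prescribe $\dot\Theta_j\equiv[X,\Theta_j(0)]$ modulo $\mathfrak b[\![u]\!]$, which is supported on the subdiagonal, and prescribe $0$ at the other embeddings. Define the $\dot C_{j'}$ by \eqref{eq:matrix}. They are divisible by $u$ because the gaps are less than $pe$. By \eqref{eq:surj} with $m=1$, this tangent vector is realized with $X_j\equiv X$, and $X_{j'}\equiv0$ for $j'\ne j$, modulo $u$. It has $\dot T_r/T_r=\sum_{i>n-r}X_{ii}$, and $X$ was arbitrary.
\end{proof}

Let $\sigma=F(\lambda)$ be moderate. For a finite set $\Sigma\subset\F^\times$, let $\mathrm{Ord}_\Sigma(\sigma)$ be the set of upper triangular representations whose $i$th diagonal character is $\overline\varepsilon^{\,n-i}\omega^{\lambda_i}\mathrm{unr}(a_i)$, with $a_i/a_l\notin\Sigma$ for $i\ne l$. We define $\cX_\sigma$ as the intersection over $\Sigma$ of the closures of these sets in $\cX$. This is the irreducible component which \cite[Theorem 6.5.1]{EG} attaches to $\sigma$, up to conventions, although we use only the definition. By \eqref{eq:rescale} in rank one and Proposition \ref{prop:cyclic}(3),
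\begin{equation}\label{eq:top}
\cX\big(\lambda+\eta+p(e-1)\eta\big)\subset\cX_\sigma .
\end{equation}

\subsection{Cuts}
For a decreasing $\mu\in\Z^n$, call $J\subset[n]$ \emph{admissible} if there is no pair $l<i$ with $l\notin J$, $i\in J$ and $\mu_l\equiv\mu_i+1$ modulo $p$. In other words, in passing from $\mu$ to $\mu+\one_J$, no difference $\mu_l-\mu_i$ with $l<i$ decreases onto a multiple of $p$.

\begin{prop}\label{prop:cut}
Suppose that the gaps of $\mu$ lie in $(3pe/4,pe)$ and are prime to $p$. Fix $j$ and $1\le r<n$. For $J\subset[n]$ of size $r$, let $\mu^J$ be obtained from $\mu$ by adding $\one_J$ to $\mu_j$ and subtracting $p\one_{[r]}$ from $\mu_{j+1}$. If $J$ is admissible for $\mu_j$, then $\cX(\mu^J)\subset\cX(\mu)$.
\end{prop}

\begin{proof}
Let $\mathcal Z\subset\cT(\mu)$ be the locus where $\psi_{j+1,r}$ has valuation exactly one and all other $\psi$ are units. Near a point of $\mathcal Z$, every point is either cyclic or in $\mathcal Z$. We show that every cyclic point of $\cT(\mu^J)$ has the same image in $\cX$ as a point of $\mathcal Z$, and that $\dim\mathcal Z<\delta(\mu)$. By Proposition \ref{prop:cyclic}(1), $\mathcal Z$ then lies in the closure of the cyclic locus, and the result follows. Only the $j$th component of the lattice is modified below, and $x$ and $y$ denote its two bases.

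Let $M'$ be a cyclic point of $\cT(\mu^J)$. By admissibility and the shape of $C(0)$, the subspace $U=\langle x_l:l\notin J\rangle$ of $M'^{(j)}/u$ is $\nabla$-stable. Let $M^{(j)}$ be its preimage. By \eqref{eq:transv}, a constant upper unipotent change of $y$ makes $U=\langle y_{r+1},\dots,y_n\rangle$. Then $M^{(j)}$ has the bases $xu^{\one_J}$ and $yu^{\one_{[r]}}$, so $M$ has type $\mu$. This change multiplies $\psi_{j+1,r}$ by $u$ and leaves the other $\psi$ as units. So $M\in\mathcal Z$, and it has the same image as $M'$ by Proposition \ref{prop:galois}.

Conversely, let $M\in\mathcal Z$. The subspace $V=\langle y_1,\dots,y_r\rangle$ of $M^{(j)}/u$ is $\nabla$-stable. Let $M'^{(j)}$ be the lattice with basis $yu^{-\one_{[r]}}$. The semisimple part of $C_j(0)$ is $-\mu_j$, so $V$ is graded. By the Bruhat decomposition, a constant lower triangular change of $x$ commuting with $\mu_j\bmod p$ makes $V=\langle x_i:i\in J'\rangle$ for some $J'$ of size $r$. Such a change comes from $\mathcal G_j$. Thus $M'$ has type $\mu^{J'}$, and it is cyclic because $\psi_{j+1,r}$ has been divided by $u$.

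On the reduced stratum of $\mathcal Z$ where $J'$ is constant, this defines a representable morphism to the cyclic locus of $\cT(\mu^{J'})$. Its fibres are finite by \eqref{eq:transv}, since $M$ is recovered from an invariant subspace of $M'^{(j)}/u$. By Proposition \ref{prop:cyclic}(2), $\dim\mathcal Z\le\max_{J'}\delta(\mu^{J'})$. Every non-simple root contributes $e$ to both $\delta(\mu)$ and $\delta(\mu^{J'})$, and a gap $g$ contributes $\lceil g/p\rceil$. As $p\nmid g$, adding $\one_{J'}$ does not increase any contribution, and subtracting $p\one_{[r]}$ lowers one of them. So $\delta(\mu^{J'})<\delta(\mu)$.
\end{proof}

The last step fails for a gap divisible by $p$. This is why we restrict to moderate weights.

\section{The cutting algorithm}\label{sec:comb}

In this section we work at a single embedding, and we assume \eqref{star}.

\subsection{Separating the residues}
A \emph{class} of $\nu\in\Z^n$ is the set of indices at which $\nu$ has a given residue modulo $p$. We rank the members of a class $1,2,\dots$ in order of decreasing entry, breaking ties by index. Put
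\[
\Delta_\nu(b)=N_\nu(b-1)-N_\nu(b)=\#\{i:\nu_i\equiv b,\ \nu_i\ge b\}.
\]
Raising the entry of rank $a$ in a class by one increases $N_\nu(b)$ by one, for those $b$ of that residue with $\Delta_\nu(b)\ge a$. Lowering it by one decreases $N_\nu(b-1)$ by one, for the same $b$.

\begin{lemma}\label{lem:step}
Let $\mu$ be strictly decreasing, $\nu\uparrow\mu$ and $I\subset[n]$. There are a set $J$ with $|J|=|I|$, and a sum $\beta$ of distinct roots $\alpha_{il}$ with $i\in I$ and $l\notin I$, such that:
\begin{enumerate}
\item $\nu+\one_I+\beta\uparrow\mu+\one_J$;
\item $J$ is admissible for $\mu$;
\item $J$ meets each class of $\mu$ in an initial segment.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $\beta=0$. If $I$ has $q$ members in a class of $\nu$, put into $J$ the first $q$ members of the corresponding class of $\mu$. For $b$ of that residue,
\[
N_{\nu+\one_I}(b)\le\min(N_\nu(b)+q,N_\nu(b-1))\le\min(N_\mu(b)+q,N_\mu(b-1))=N_{\mu+\one_J}(b),
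\]
with equality for $b\ll0$. So (1) and (3) hold. Write $\nu'=\nu+\one_I+\beta$ and $\mu'=\mu+\one_J$. Then $I$ and $J$ have equally many members in corresponding classes of $\nu'$ and $\mu'$. We now modify $(J,\beta)$, keeping these three properties, until (2) holds.

Suppose (2) fails. Then some class of $\mu'$, with $q$ members in $J$, contains a nonmember of $J$ before a member. Let $l$ be its first nonmember and $i$ its last member. Their ranks satisfy $a_l\le q<a_i$. In the corresponding class of $\nu'$, choose $i'\in I$ of rank at least $q$, and $l'\notin I$ of rank at most $q+1$. Replace $J$ by $J\cup\{l\}\setminus\{i\}$, and $\beta$ by $\beta+\alpha_{i'l'}$. This raises $\mu'_l$ and $\nu'_{i'}$, and lowers $\mu'_i$ and $\nu'_{l'}$.

If $N_{\nu'}(b)$ increases and $N_{\mu'}(b)$ does not, then $\Delta_{\nu'}(b)\ge q\ge a_l>\Delta_{\mu'}(b)$. So the inequality at $b$ was strict before the move. If $N_{\mu'}(b-1)$ decreases and $N_{\nu'}(b-1)$ does not, then $\Delta_{\mu'}(b)\ge q+1>\Delta_{\nu'}(b)$. So the inequality at $b-1$ was strict. Thus (1) is preserved, and the other two properties are preserved by the choice of $l$ and $i$.

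Each move lowers $\sum_{i\in J}i$, so there are at most $n^2/4$ moves. Just after $\alpha_{i'l'}$ is used, $\nu'_{i'}-\nu'_{l'}\equiv2$. Each later move increases this difference by $0$, $1$ or $2$. As $p>n^2$, no root is used twice.
\end{proof}

We call the passage from $(\nu,\mu)$ to $(\nu+\one_I+\beta,\mu+\one_J)$ a \emph{step along $I$}.

\begin{prop}\label{prop:separate}
Let $\mu$ have gaps in $[1,p-1-4n^5]$, and let $\nu\uparrow\mu$. Let $I_1\subset\dots\subset I_{n-1}$ be subsets of $[n]$ with $|I_r|=r$. There is a sequence of at most $4n^5$ steps along the $I_r$, using each $r$ at least $3n^4$ times, after which the entries of $\mu$ are distinct modulo $p$. Throughout, the gaps of $\mu$ stay in $[1,p-1]$.
\end{prop}

\begin{proof}
Permute the entries of $\nu$ so that $I_r=[r]$. Take $3n^4$ steps along each $[r]$. Then, as long as two entries of $\nu$ are congruent, take a step along an $[r]$ containing exactly one of the two indices. We show that this second phase ends within $n^5$ steps. The assertion on gaps then follows from admissibility, since a step changes a gap by at most one.

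Consider the first $4n^5$ steps. For $l<i$, the difference $\mu_l-\mu_i$ meets at most one multiple of $p$. By Lemma \ref{lem:step}(2) it can arrive there only from below, and by (3) it can leave only upwards. So the partition of $[n]$ into classes of $\mu$ changes in at most $n(n-1)$ steps.

An entry of $\nu$ moves by at most $n$ in a step, and so by at most $4n^6$ in all. Since $p>10n^7$, some residue is never reached or crossed. Starting from it, number the occupied residues in increasing order, and let $t(i)$ be the number of the residue of $\nu_i$.

Consider a step of the second phase, along $[r]$, which does not change the partition. Each occupied residue moves by $0$ or $1$ and keeps its multiplicity. An entry $\nu_i$ with $i\le r$ increases, so $t(i)$ does not decrease. An entry with $i>r$ does not increase, so neither does $t(i)$. The two congruent entries move by different amounts, so some $t(i)$ changes. Since $\sum t(i)$ is unchanged, $\sum i\,t(i)$ strictly decreases. This positive integer is less than $n^3$, so there are fewer than $n^3$ consecutive steps of this kind. The second phase therefore has at most $(n^2-n+1)n^3\le n^5$ steps.
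\end{proof}

\subsection{Two lemmas on permutohedra}
By \eqref{eq:rescale}, the steps taken at one embedding have a cost at the next. The following lemma shows that this cost can always be met. The description of the vertices in its proof is also used in \cite{CKM}.

\begin{lemma}\label{lem:slack}
Let $\zeta\prec(e-1)\eta$ be decreasing. Let $0\le b_r\le4n^5$, and let $\beta=\sum_{i<l}\beta_{il}\alpha_{il}$ with $0\le\beta_{il}\le4n^5$. Then
\[
\zeta-\sum_rb_r\one_{[r]}-\beta\ \prec\ \sum_{r=1}^{n-1}(e-1-b_r)\one_{[r]} .
\]
\end{lemma}

\begin{proof}
The decreasing vectors in $P(\eta)$ form a polytope of dimension $n-1$. For each $r<n$ it has two defining inequalities, $x_r\ge x_{r+1}$ and $\sum_{i\le r}x_i\le\sum_{i\le r}\eta_i$, and these cannot both be equalities. At a vertex exactly one is an equality for each $r$. So every vertex is obtained by averaging $\eta$ over consecutive blocks, and has the form $(\eta+w\eta)/2$. Thus $\zeta\in g\eta+P(g\eta)$, where $g=(e-1)/2\ge8n^5$.

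Since $P(\eta)$ is the sum of the segments $[\one_{\{i\}},\one_{\{l\}}]$, we have $4n^5\eta-\beta\in P(4n^5\eta)$. The vector $(g-4n^5)\eta-\sum b_r\one_{[r]}$ is decreasing. Adding these three contributions gives the result.
\end{proof}

Let $d\in\F_p^n$. A sequence $I_1,\dots,I_s$ of proper nonempty subsets of $[n]$, of weakly decreasing sizes, is a \emph{schedule for $d$} if, for each $t$, the entries of $d-\sum_{t'<t}\one_{I_{t'}}$ indexed by $I_t$ are distinct. Its \emph{weight} is $\sum\one_{I_t}$ and its \emph{shape} is $\sum\one_{[|I_t|]}$.

\begin{lemma}\label{lem:schedule}
Let $d\in\F_p^n$ have distinct entries, and let $\zeta\prec m$ be integer vectors with $m$ decreasing and $m_n=0$. There is a schedule for $d$, of weight $\zeta'$ and shape $m'$, such that $m-m'$ is decreasing, $m_1-m_1'\le2n^4$, and $\zeta-\zeta'\prec m-m'$.
\end{lemma}

\begin{proof}
Since $P(m)=\sum(m_r-m_{r+1})P(\one_{[r]})$, we can write $\zeta=\sum t_I\one_I$ with real $t_I\ge0$ and $\sum_{|I|=r}t_I=m_r-m_{r+1}$. These linear equations have rank at most $2n-2$, so we may assume that at most $2n-2$ of the $t_I$ are nonzero. Order these sets by decreasing size, and repeat each one $n_I$ times. Here $n_I=0$ if $t_I<n^3$, and otherwise $n_I$ is one of the $n^3$ integers in $(t_I-n^3,t_I]$. Any such choice satisfies the three conditions on $\zeta'$ and $m'$.

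The schedule condition need only be checked at the first occurrence of each $I$. It requires fewer than $n^3$ affine functions of the $n_I$ to be nonzero modulo $p$. Each function is either a nonzero constant $d_i-d_l$, or has coefficient $\pm1$ in one of the variable $n_I$. So each excludes a proportion of at most $n^{-3}$ of the choices, and some choice remains.
\end{proof}

\section{Semisimple points on ordinary components}\label{sec:tame}

\subsection{Degenerating a cyclic vector}
Let $d\in\F_p^n$ have distinct entries. Let $M=\bigoplus\F[\![u]\!]b_i$, with the connection $\nabla b_i=d_ib_i$. If $v=\sum v_ib_i$ with all $v_i$ units, then $v,\nabla v,\dots,\nabla^{n-1}v$ is a basis of $M$ by Vandermonde's determinant. For $m\in\Z^n$ put
\[
\Lambda(v,m)=\bigoplus_{a=1}^n\F[\![u]\!]\,u^{-m_a}\nabla^{a-1}v .
\]
The next proof is an instance of the m\'ethode d'Horace \cite{Hir}.

\begin{lemma}\label{lem:horace}
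Suppose there is a schedule for $d$ of weight $\zeta$ and shape $m$. Then there is a family of lattices $\Lambda_s$ over the affine line, with a basis $(z_i(s))$, such that $z_i(0)=u^{-\zeta_i}b_i$ and each $\Lambda_s$ with $s\ne0$ has the form $\Lambda(v,m)$.
\end{lemma}

\begin{proof}
We first claim that, for general $v$, the square linear system
\begin{equation}\label{eq:pade}
\sum_ig_i\,(\theta+d_i)^{a-1}v_i\equiv0\pmod{u^{m_a}}\qquad(1\le a\le n)
\end{equation}
has no nonzero solution in polynomials $g_i$ with $\deg g_i<\zeta_i$. We prove this for arbitrary $d$, by induction on the length of the schedule $I_1,I_2,\dots$. It suffices to find one $v$ with this property, and its entries need not be units.

Take $v_i=uv_i'$ for $i\notin I_1$, and take $v_i=v'_i$ to be a unit for $i\in I_1$. The constant terms of \eqref{eq:pade} for $a\le|I_1|$ form a Vandermonde system, so $g_i(0)=0$ for $i\in I_1$. Dividing \eqref{eq:pade} by $u$ gives the system for $v'$, with exponents $d+1-\one_{I_1}$ and schedule $I_2,I_3,\dots$. For general $v'$ this has no nonzero solution, which proves the claim.

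Fix a general $v$, with unit entries. Put $\Lambda=\Lambda(v,m)\supset M$ and $L=\bigoplus u^{-\zeta_i-1}\F[u^{-1}]b_i$. Under the residue pairing, the solutions of \eqref{eq:pade} are the linear forms on $M[1/u]$ which vanish on $\Lambda+L$. Since $\sum m_a=\sum\zeta_i$, we conclude that $\Lambda\oplus L=M[1/u]$. So $\Lambda$ has a basis $z_i\in u^{-\zeta_i}b_i+L$. Write it as $z=(u^{-\zeta_i}b_i)_i\,H(u)$, where $H\in1+u^{-1}\mathrm{Mat}_n(\F[u^{-1}])$. The determinant of $H$ has valuation zero, so it equals $1$.

Put $z(s)=(u^{-\zeta_i}b_i)_i\,H(u/s)$, which is polynomial in $s$. For $s\ne0$, it is the image of $z$ under the map $u^tb_i\mapsto s^{-t-\zeta_i}u^tb_i$. This map preserves $M$ and commutes with $\nabla$, so $\Lambda_s$ has the required form.
\end{proof}

\begin{prop}\label{prop:final}
For each $j$, let $\mu_j$ have gaps in $[1,p-1]$ and distinct entries modulo $p$. Let $m_j$ have last entry $0$ and gaps in $[e-1-4n^5,\,e-1-3n^4]$. Suppose that $\rhobar$ is semisimple and has a monomial basis of exponent $\gamma=\nu+p\zeta$, with $\nu_j\uparrow\mu_j$ and $\zeta_j\prec m_j$. Then $\rhobar\in\cX(\mu+pm)$.
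\end{prop}

\begin{proof}
Let $M$ be the lattice spanned by the monomial basis, and define $\nabla b^{(j)}_{w_j(i)}=-\gamma_{j,i}b^{(j)}_{w_j(i)}$. These exponents are distinct modulo $p$ for each $j$. We keep $(M,\nabla)$ fixed and deform the Frobenius.

Fix $j$ and drop it from the weights. Apply Lemmas \ref{lem:schedule} and \ref{lem:horace} to $M^{(j-1)}$ and $(\zeta,m)$. We obtain $\zeta'$, $m'$, and a family $\Lambda_s$ of shape $m'$ with $z_i(0)=u^{-\zeta_i'}b_i^{(j-1)}$. The vector $m'$ is strictly decreasing. For $s\neq0$, and hence for all $s$,
\begin{equation}\label{eq:pole}
u^{e-1-3n^4}\nabla\Lambda_s\subset\Lambda_s,\qquad M^{(j-1)}\subset\Lambda_s\subset u^{-m_1'}M^{(j-1)} .
\end{equation}
Put $\mu''=\mu+p(m-m')$ and $\nu''=\nu+p(\zeta-\zeta')$. Then $\nu''\uparrow\mu''$ and $\mu''_1-\mu''_n\le p(n-1+2n^4)$.

Let $\mathcal S$ be the orbit closure \eqref{eq:closure} for $\mu''$. Using the basis $\ph(z(s))$, the irreducible variety $\mathbb A^1\times\mathcal S$ parametrizes graded lattices $L$ in the abstract pullback $\F(\!(u)\!)\otimes_\ph M^{(j-1)}$. At the point $o=(0,u^{-\nu''})$, the lattice $L$ has the basis $u^{-\gamma_i}\ph(b_i^{(j-1)})$. Extend this to a homogeneous basis $(\ell_i)$ of $L$ on an affine neighbourhood $U_j$ of $o$. Define the linearized Frobenius at $j$ by $\ell_i\mapsto t_{j,i}b^{(j)}_{w_j(i)}$. Doing this for all $j$ gives an \'etale $\ph$-module over $U=\prod U_j$, in which $M$ is graded and $M^{(j)}$ is identified with $L$.

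We check that $(M,\nabla)$ is a log lattice. We have $u^{-\mu_n''}\ph^*\Lambda_s\subset L\subset u^{-\mu_1''}\ph^*\Lambda_s$. With \eqref{eq:pole}, this gives condition (1) of the definition. It also shows that if $u^a\ph(y)\in L$, then
\[
u^a\ph(u^e\nabla y)\in u^{p(1+3n^4)-(\mu_1''-\mu_n'')}L\subset u^{pn}L\subset u^{ne}L .
\]
As $\ell_i$ has degree $-\gamma_i$ and $\nabla\ell_i=-\gamma_i\ell_i$, the congruence \eqref{eq:log} holds. So Proposition \ref{prop:galois} gives a morphism $U\to\cX$.

At the base point the \'etale $\ph$-module is that of $\rhobar$. By uniqueness, the Galois action there is diagonal in the monomial basis, so the representation is tame. A tame representation is determined by its restriction to $G_{K_\infty}$. Hence the base point maps to $\rhobar$.

It remains to see that a general point of $U$ is cyclic of type $\mu+pm$. For $s\ne0$ write $\Lambda_s=\Lambda(v,m')$ and $y=(v,\nabla v,\dots,\nabla^{n-1}v)$. Upper triangular matrices stabilize $u^{-\mu''}\F[\![u]\!]^n$. So a general $L$ has a basis $\ph(yu^{-m'}N)u^{-\mu''}$, with $N\in\GL_n(\F[\![u]\!])$ lower unipotent. This basis equals $\ph(y')u^{-\mu-pm}$, where $y'=y\,u^{-m'}Nu^{m'}\equiv y$ modulo $u$. So the type is $\mu+pm$, and $\Theta_j(0)$ is a companion matrix.
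\end{proof}

\subsection{The local theorem}
We use the following standard fact. Suppose that a mod $p$ representation is upper triangular, and that its diagonal characters are \emph{generic}, meaning $\chi_i/\chi_l\ne1,\overline\varepsilon^{\pm1}$ for $i\neq l$. Then the relevant groups $H^2$ vanish, so its triangular deformation ring is formally smooth and any lifts of the $\chi_i$ occur on the diagonal. If these lifts are (potentially) crystalline with strictly decreasing Hodge--Tate weights, then so is the triangular lift. We call such lifts \emph{ordinary}.

\begin{proof}[Proof of Theorem \ref{thm:local}]
For $\Sigma$ large, every point of $\mathrm{Ord}_\Sigma(\sigma)$ has an ordinary crystalline lift of any Hodge type lifting $\sigma$. The crystalline substacks of $\cX$ are closed and $\cO$-flat \cite[Theorem 4.8.12]{EG}, so $(4)\Rightarrow(3)$. Clearly $(3)\Rightarrow(2)$, and $(2)\Rightarrow(1)$ is Proposition \ref{prop:elim}.

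Assume (1), and put $\mu=\lambda+\eta$. Apply \eqref{eq:rescale} with $\kappa=-\zeta_j$ at each $j$. After renaming, $\rhobar$ has a monomial basis of exponent $\nu+p\zeta$, with $\nu_j\uparrow\mu_j$ and $\zeta_j\prec(e-1)\eta$.

For each $j$, choose a chain $(I_r)$ such that $w_j(I_r)$ indexes the $r$ largest entries of $\zeta_{j+1}$. As $\sigma$ is moderate, Proposition \ref{prop:separate} applies to $(\nu_j,\mu_j)$ and this chain. Let $(\nu_j^1,\mu_j^1)$ be the result, and let $b_{j,r}$ be the number of steps along $I_r$. Put
\[
m_{j+1}=\sum_r(e-1-b_{j,r})\one_{[r]},\qquad\zeta^1_{j+1}=\zeta_{j+1}-w_j(\nu^1_j-\nu_j).
\]
By Lemma \ref{lem:slack}, $\zeta^1_{j+1}\prec m_{j+1}$. By \eqref{eq:rescale}, $\rhobar$ has a monomial basis of exponent $\nu^1+p\zeta^1$. So $\rhobar\in\cX(\mu^1+pm)$ by Proposition \ref{prop:final}.

On the other hand, $\mu^1+pm$ is obtained from $\mu+p(e-1)\eta$ by a succession of cuts, one for each step, using the admissible sets $J$ of Lemma \ref{lem:step}. Every intermediate gap has the form $g+p(e-1-b)$ with $1\le g\le p-1$ and $0\le b\le4n^5$. It is therefore prime to $p$ and lies in $(3pe/4,pe)$. By Proposition \ref{prop:cut} and \eqref{eq:top},
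\[
\rhobar\in\cX(\mu^1+pm)\subset\cX(\mu+p(e-1)\eta)\subset\cX_\sigma.\qedhere
\]
\end{proof}

\section{Base change and potential diagonalizability}\label{sec:PD}

\subsection{The Kisin resolution}
Put $\pi_0=\pi^e$, a uniformizer of $K_0$, and fix a compatible system of roots of $\pi_0$ containing $\pi$. In this section $L$ denotes a field $K_0'(\pi_0^{1/r})$, with $K_0'/K_0$ finite unramified and with uniformizer $\pi_0^{1/r}$. Kisin modules are compatible with base change between such fields. Put $L_m=L(\pi_0^{1/rp^m})$.

Let $\cK_L$ be the $\cO$-flat part of the stack of pairs consisting of a point of the crystalline stack of parallel weight $\eta$ for $L$ and a Kisin module of height at most $n-1$ in its \'etale $\ph$-module. Over a crystalline deformation ring it pulls back to Kisin's projective resolution, which is an isomorphism after inverting $p$ \cite[Proposition 1.6.4]{Kis08}. On $\cK_L$, the Frobenius on $\wedge^r$ is divisible by the $\binom r2$th power of the Eisenstein polynomial. So the traces $T_r$ of \S\ref{sec:galois}, for $\gamma=e_L\eta$, extend to functions on $\cK_L$.

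Let $\widetilde\cK_L$ be the normalization of $\cK_L$. By the theorem on formal functions, as in \cite[Corollary 2.4.10]{Kis09}, the connected components of its fibre over a residual representation correspond to the components of the generic fibre of the crystalline deformation ring. Potential diagonalizability is a property of these components \cite[\S1.4]{BLGGT}. Call a point of $\widetilde\cK_L(\F)$ \emph{good} if the crystalline representations specializing to it are potentially diagonalizable. Goodness is constant on connected components of fibres, and is unchanged by the maps $\widetilde\cK_L\to\widetilde\cK_{L'}$.

\begin{lemma}\label{lem:lift}
The stack $\cK_L$ is smooth at ordinary points with generic characters. Let $S$ be a normal irreducible stack of finite type over $\F$, carrying a family of lattices $M$ with a continuous $\ph$-equivariant action of $G_L$ on $\widetilde M$ for which $G_{L_\infty}$ fixes $M$. Suppose that a general member is ordinary of exponent $e_L\eta$ with generic characters. Then the family comes from a unique morphism $S\to\widetilde\cK_L$.
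\end{lemma}

\begin{proof}
An ordinary member with generic characters has ordinary crystalline lifts. By the uniqueness in Lemma \ref{lem:ord}, their Kisin modules all reduce to $M$. So this member is a point $z$ of $\cK_L$. Conversely, a crystalline lift specializing to $z$ has all $T_r$ units, so it is ordinary. The ordinary lifts form a formally smooth component of the crystalline deformation ring. Its strict transform in the resolution is proper and birational over it, with closed fibre $\{z\}$, and is therefore isomorphic to it. No other component passes through $z$. This proves smoothness.

Since $\cK_L$ is closed in the stack of all pairs, we obtain $S\to\cK_L$. The finite map $\widetilde\cK_L\to\cK_L$ is an isomorphism over the image of a dense open subset of the normal stack $S$. So there is a unique lift.
\end{proof}

Let $\cC_L$ be the reduced stack over $\F$ of lattices with $\inv((\ph^*M)^{(j)},M^{(j)})\prec e_L\eta$, with no Galois action. It is irreducible and normal, being modelled on a product of Schubert varieties \cite{PR}. For $g\in G_{L_m}$ we have $g(u)/u\equiv1$ modulo $u^{p^m}$. So for $m\gg0$, the iteration in the proof of Proposition \ref{prop:galois} gives a unique $\ph$-equivariant action of $G_{L_m}$ on $\widetilde M$ which fixes $M$ modulo a given large power of $u$. This is the canonical action of \cite[Chapter 4]{EG}. Lemma \ref{lem:lift} now gives morphisms
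\[
\iota:\cC_L\to\widetilde\cK_{L_m},
\]
compatible with base change. A point of $\cC_L$ is \emph{good} if its image is good. By continuity, any action as in Lemma \ref{lem:lift} restricts to the canonical one on $G_{L_m}$ for $m\gg0$. Therefore:
\begin{equation}\label{eq:compare}
\parbox{0.84\textwidth}{for $S$ as in Lemma \ref{lem:lift}, with nonconstant ratios of parameters, a point of $S$ has good image in $\widetilde\cK_L$ if and only if it has good image in $\cC_L$.}
\end{equation}
The gain is that $\cC_L$ involves no monodromy condition.

\subsection{Kisin varieties}

\begin{prop}\label{prop:good}
A point of $\cC_L$ whose \'etale $\ph$-module is trivial is good.
\end{prop}

\begin{proof}
Call the set of $r$ with $T_r\ne0$ the \emph{pattern} of a point. We first find good points of every pattern. Over $K_0$, the matrices $u^\eta g_j$, with $(g_j)\in\GL_n^f$, define log lattices with connection matrix $-\eta$, because $p\ge2n$. Their images in $\widetilde\cK_{K_0}$ are good by Fontaine--Laffaille theory \cite[Lemma 1.4.3]{BLGGT}, so by \eqref{eq:compare} they are good points of $\cC_{K_0}$. Take $g_0$ to be a product of cycles on consecutive blocks, and $g_j=1$ otherwise. This gives every pattern, and the \'etale $\ph$-module becomes trivial over a suitable $L$.

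It remains to show that goodness depends only on the pattern. We may enlarge $L$ so that its residue degree is at least $2$. The lattices in the trivial $\ph$-module which lie in $\cC_L$ form a projective variety, on whose connected components goodness and the pattern are constant. The group $\GL_n$ acts on this variety. So each component contains a torus fixed point $M^{(j)}=u^{e_L\kappa_j}\F[\![u]\!]^n$, where $\kappa$ lies in the polytope
\[
\mathcal P=\{(\kappa_j):\ \kappa_j\in\Q^n,\ \ \nu_j:=p\kappa_{j-1}-\kappa_j\prec\eta\ \text{ for all }j\}.
\]
Ramified base change does not alter $\kappa$, so we may speak of good points of $\mathcal P$.

Suppose that two such lattices $M,M'$ differ by a root at a single $j$. They are joined by the projective line of lattices between $M\cap M'$ and $M+M'$. Its other points have the form $(1+tu^aE_{il})M=(1+t^{-1}u^{-a}E_{li})M'$. Any monomial lattice is stable under one of $u^aE_{il}$ and $u^{-a}E_{li}$, and likewise with $pa$ in place of $a$. So the elementary divisors at $j$, and those at $j+1$, agree with those at one of the two ends. Hence the line lies in our variety. By convexity and base change, two points of $\mathcal P$ which differ by a rational multiple of a root at one $j$ are simultaneously good. Call this a \emph{move}.

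Say that $I$ is \emph{tight at $j$} if $\sum_{i\in I}\nu_{j,i}=\binom{|I|}2$. The sets tight at $j$ form a chain. Among the points reachable by moves, choose $\kappa$ with the fewest tight pairs $(j,I)$. Suppose that $I$ is tight at $j+1$ but not at $j$. Then there are $i\in I$ and $l\notin I$ such that no set tight at $j$ contains $i$ but not $l$. Adding a small positive multiple of $\alpha_{il}$ to $\kappa_j$ stays in $\mathcal P$, loosens $(j+1,I)$, and creates no tight pair. This is a contradiction, so the chain is the same for all $j$.

The sizes of the sets in this chain give the pattern. After a permutation of coordinates, which does not change the connected component, the pattern determines the chain. The points with this chain form a convex set, relatively open in an affine space whose direction is spanned by roots placed at single embeddings. Any two of its rational points are joined by a sequence of small moves.
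\end{proof}

\subsection{Lifts of small slope}
Let $\sigma=F(\lambda)$, and let $\tau=\bigoplus_i\widetilde\omega^{\lambda_i}$ be the inertial type formed by the Teichm\"uller lifts. Consider potentially crystalline representations of parallel weight $\eta$ and type $\tau$. For $t>0$, call such a representation \emph{$t$-ordinary} if its Weil--Deligne representation is, up to semisimplification, $\bigoplus_i\mathrm{WD}(\varepsilon^{n-i}\widetilde\omega^{\lambda_i})\otimes\mathrm{unr}(a_i)$ with $|v_p(a_i)|<t$.

\begin{thm}\label{thm:PD}
Let $\rhobar\in\cX_\sigma$ be semisimple. Then its potentially crystalline deformation ring of weight $\eta$ and type $\tau$ has a potentially diagonalizable component which contains $t$-ordinary points for every $t>0$.
\end{thm}

\begin{proof}
Choose $L/K$ tame and Galois, trivializing $\rhobar$ and $\tau$. Define $\cK^\tau$ and its normalization $\widetilde\cK^\tau$ as above, using the potentially crystalline stack of weight $\eta$ and type $\tau$ for $K$, and Kisin modules over $L$. Then $\widetilde\cK^\tau$ is proper over $\cX$ and maps to $\widetilde\cK_L$. Its Kisin module carries descent data. Let $T_r^\tau$ be the part of the trace $T_r$ coming from the isotypic component which corresponds to $\prod_{i>n-r}\widetilde\omega^{\lambda_i}$.

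For $\Sigma$ large, the points of $\mathrm{Ord}_\Sigma(\sigma)$ have ordinary lifts of weight $\eta$ and type $\tau$. Consider the closure in $\widetilde\cK^\tau$ of the reductions of these lifts. It is independent of $\Sigma$ for $\Sigma$ large, and its image in $\cX$ contains $\rhobar$. On each of its irreducible components, $T_r^\tau=T_r$ is generically nonzero and the ratios of the parameters are nonconstant. Choose a smooth irreducible curve $S$ mapping to it, on which these properties still hold, with a point mapping to some $z$ above $\rhobar$. By Proposition \ref{prop:good} and \eqref{eq:compare}, the image of $z$ in $\widetilde\cK_L$ is good.

Let $A$ be a versal ring of $\widetilde\cK^\tau$ at $z$, a normal flat local domain. Its points in characteristic zero lie on a single potentially diagonalizable component. The element $T=\prod_rT_r^\tau$ is not nilpotent in $A/\varpi$, as one sees on $S$. So $T^N/\varpi\notin A$ for every $N$. A function bounded by $1$ on the rigid generic fibre of $A$ lies in $A$ \cite[Proposition 7.3.6]{dJ}. Hence there are points at which all $v_p(T_r^\tau)$ are arbitrarily small.

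Up to a unit, $T_r^\tau$ is a sum of products of $r$ eigenvalues of $\ph^{f_L}$, divided by $p^{f_L\binom r2}$. The sum is over the subsets whose inertial characters have the prescribed product. The Newton polygon lies above the Hodge polygon. So at these points the slopes are close to $0,1,\dots,n-1$, and the product of the $r$ eigenvalues of least slope must occur in $T_r^\tau$. Thus the slope close to $n-i$ belongs to the character $\widetilde\omega^{\lambda_i}$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Global setup}\label{sec:setup}
Let $F/F^+$ be a CM extension which is unramified at all finite places and split above $p$. Let $G/F^+$ be a unitary group of rank $n$ which is compact at infinity, quasi-split at all finite places, and split by $F$. Choose a place of $F$ above each $v\mid p$. This identifies $G(F_v^+)$ with $\GL_n(F_v^+)$, and defines $\rhobar_v$. As in \cite[\S7.1]{LLLM18}, $W(\rbar)$ is the set of Serre weights $\sigma$ such that $S(U,\sigma)_{\mathfrak m}\ne0$ for some level $U$ maximal at $p$, where $\mathfrak m$ is the ideal attached to $\rbar$.

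We normalize the Galois representations so that forms with algebraic coefficients of highest weight $\lambda$ have Hodge--Tate weights $\lambda+\eta$, and we normalize types compatibly. The \emph{Taylor--Wiles conditions} are that $\rbar$ is ramified only at split places, that $\rbar|_{G_{F(\zeta_p)}}$ is irreducible, and that $\zeta_p\notin\overline F^{\ker\ad\rbar}$. The image is then adequate, since $p>2(n+1)$. We say that $\rbar$ is \emph{potentially diagonalizably automorphic} if it has a lift which comes from a regular algebraic conjugate self-dual cuspidal representation and is potentially diagonalizable above $p$. This is the hypothesis made in \cite{BLGG}. It holds, for example, if $\rbar$ has an ordinary potentially crystalline automorphic lift.

\subsection{Patching and slopes}
Put $G_p=\prod_{v\mid p}\GL_n(F_v^+)$, with its standard maximal compact subgroup $K_p$. For each $v\mid p$, fix a potentially diagonalizable component $\mathcal Y_v$ of a potentially crystalline deformation ring of $\rhobar_v$ of weight $\eta$. By \cite[Theorem 4.4.1]{BLGGT}, $\rbar$ has an automorphic lift on these components. Patch at a tame level at which this lift occurs, as in \cite[\S2]{CEGGPS} and, for all places above $p$ at once, \cite[Th\'eor\`eme 3.5]{BHS}. Let $\Pi$ be the continuous $\cO$-dual of the patched module. It is a $\varpi$-adically complete torsion-free representation of $G_p$, with the following properties.
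\begin{enumerate}
\item[(a)] If $\sigma\notin W(\rbar)$, then $\Hom_{K_p}(\sigma^\vee,\Pi/\varpi)=0$.
\item[(b)] Suppose that $x\in\prod\mathcal Y_v$ corresponds under the local Langlands correspondence to a generic representation $\pi_x$ of $G_p$. Then $\pi_x$ embeds in $\Pi[1/p]$ after extension of scalars.
\end{enumerate}
Property (a) is Nakayama's lemma. For (b), the support of the patched module of the type is a union of components, so it has a point above $x$; then apply \cite[Lemma 4.18 and Theorem 4.35]{CEGGPS}. The generic points form a dense Zariski open subset of $\prod\mathcal Y_v$.

\begin{proof}[Proof of Theorem \ref{thm:global}]
If $\sigma=\bigotimes\sigma_v$ is modular, then each $\rhobar_v$ has a crystalline lift of a Hodge type lifting $\sigma_v$. So Proposition \ref{prop:elim} gives the forward implication.

Conversely, let the $\sigma_v\in\Wex(\rhobar_v)$ be moderate. Then $\rhobar_v\in\cX_{\sigma_v}$ by Theorem \ref{thm:local}. Let $\mathcal Y_v$ be the component given by Theorem \ref{thm:PD}, and form $\Pi$. Suppose that $\sigma\notin W(\rbar)$.

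Let $P^-=HN^-$ be the parabolic subgroup which stabilizes the line in $\sigma^\vee$ fixed by the lower unipotent matrices. Let $\chi$ be the character of $H$ on this line, and let $P=HN$ be the opposite parabolic. By \cite{CL}, $\sigma^\vee$ is the image of the standard intertwining map $\mathrm{Ind}_{P^-}\chi\to\mathrm{Ind}_P\chi$ over the residue fields. Let $\mathcal J^-,\mathcal J\subset K_p$ be the parahoric subgroups attached to $P^-$ and $P$, and let $N_0^-=N^-\cap K_p$. Choose an element $h$ in the centre of $H$, whose entries are powers of the uniformizers, which strictly contracts $N^-$. The operator
\[
\mathbf U=\sum_{x\in N_0^-/hN_0^-h^{-1}}xh
\]
acts on the $(\mathcal J^-,\chi)$-eigenvectors of any representation of $G_p$.

Let $y$ be such an eigenvector in $\Pi/\varpi$. Summing first over those $x$ which are trivial in the residue fields produces a $(\mathcal J,\chi)$-eigenvector. The remaining sum is the intertwining map. So $\mathbf Uy$ generates a quotient of $\sigma^\vee$ under $K_p$; compare \cite[\S2]{Her11}. By (a), $\mathbf Uy=0$. Thus $\mathbf U$ is divisible by $\varpi$ on the eigenvectors in $\Pi$, and all its eigenvalues there, over any extension of scalars, have valuation at least $v_p(\varpi)$.

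Being $t$-ordinary is an open condition, so for every $t>0$ we can choose a generic $t$-ordinary point $x\in\prod\mathcal Y_v$. Then $\pi_x$ is an irreducible tame principal series. Its Jacquet module shows that $\mathbf U$ has an eigenvalue on the $(\mathcal J^-,\chi)$-eigenvectors of $\pi_x$ which is a unit times a fixed Laurent monomial in the $a_i$. This is the eigenvalue which is a unit at an ordinary point. Its valuation tends to $0$ with $t$, and by (b) it occurs in $\Pi$. This is a contradiction, so $\sigma\in W(\rbar)$.
\end{proof}

\end{document}
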